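\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RM}{\mathsf{RM}}
\DeclareMathOperator{\bias}{bias}

\title{Sums of Small-Bias Distributions Do Not Fool Small Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Reingold and Vadhan asked whether the XOR of two independent samples from any distribution with small enough inverse-polynomial bias fools read-once branching programs of polynomial width. A positive answer, for any constant number of samples, would imply $\mathsf{BPL}=\mathsf{L}$. We show that the answer is negative, already for the width-$3$ program that counts modulo $3$. For every $t$ up to order $\log n/(\log\log n)^2$, we construct a distribution on $n$ bits with bias $\exp(-n^{\Omega(1/(t\log\log n))})$ such that the XOR of $t$ samples always has Hamming weight divisible by $3$. For two summands we give a second counterexample with bias $2^{-\Omega(n)}$, which is optimal. Both examples come from linear codes in odd characteristic. They leave open the possibility that sums of particular small-bias generators fool small space, but a proof would have to use more than their bias.
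\end{abstract}

\section{Introduction}

A central problem in complexity theory is whether randomness helps algorithms that have little memory. To show that $\mathsf{BPL}=\mathsf{L}$, it would suffice to construct an explicit pseudorandom generator with seed length $O(\log n)$ for read-once branching programs of length and width $n$. Nisan's generator~\cite{Nis92} has seed length $O(\log^2 n)$.

Logarithmic seed length is available for a simpler class of tests, the parities. Distributions that fool parities are said to have \emph{small bias}, and bias $\varepsilon$ can be achieved with $O(\log(n/\varepsilon))$ random bits~\cite{NN93,AGHP92}. Such distributions fool programs of width $2$ (see~\cite{BDVY13}), but need not fool programs of width $3$. They become much more powerful when several independent samples are added modulo $2$. In particular, the work of Bogdanov and Viola~\cite{BV10}, Lovett~\cite{Lov09} and Viola~\cite{Vio09} shows that a sum of $d$ samples fools all polynomials of degree $d$ over $\FF_2$. Reingold and Vadhan asked whether a sum of two samples with inverse-polynomial bias also fools small space (see~\cite{MZ09,LV17}).

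Several limitations of such sums have been proved. Meka and Zuckerman~\cite{MZ09} showed that a sum of distributions with constant bias can fail to fool a linear function modulo $3$. Lee and Viola~\cite{LV17} reduced the bias in this result to $n^{-a}$ for a fixed $a>0$. For every $C$, they also gave an $n^{-C}$-biased distribution whose two-fold sum is distinguished from uniform in one-way space $O(C\log n)$. Neither result answers the question, which allows $C$ to be chosen after the space bound. The earlier examples with much smaller bias use stronger tests, such as $\mathsf{NC}^2$ circuits~\cite{BDVY13,LV17}. More recently, Derksen, Ivanov, Lee and Viola~\cite{DILV24} ruled out the related proposal of adding noise to one small-bias sample. Their examples are symmetric. They proved that symmetric examples cannot work for the sum of two samples, and left that case open.

Our starting point is the idea behind the counterexamples of Holmgren and Wein~\cite{HW21} to the low-degree conjecture. A random word of a code with large dual distance is exactly uniform on all small sets of coordinates, yet it has global algebraic structure that can survive an operation meant to destroy structure. This idea has since led to stronger counterexamples in average-case complexity~\cite{BHJK25,Mao26,BLRS26}. In those works the operation is noise. Noisy codewords also appear in the earlier space-bounded example of~\cite{LV17}, where the noise serves to remove the bias of large parities. For our purpose noise is an obstacle, since bounded independence together with noise does fool small space~\cite{FK18}.

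We apply the idea to the operation of adding independent samples, and we take the code over a field of \emph{odd} characteristic. There the XOR of bits is a multiplication, so the structure that survives is low degree. The strategy of confining the support to a small space over $\FF_3$ and then multiplying is due to Meka and Zuckerman~\cite{MZ09}, and was developed in~\cite{LV17}. Our contribution is to make it compatible with very small bias. The first result (Theorem~\ref{thm:many}) answers the question negatively for any constant number of summands, and even for a nearly logarithmic number. Its main ingredient is that the zero set of a random low-degree polynomial removes the bias of large parities much as noise does. The second result (Theorem~\ref{thm:two}) reaches exponentially small bias for two summands, using a ternary code and its dual. To our knowledge, no example with bias $n^{-\omega(1)}$ was previously known, even for two summands and polynomial width.

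\subsection*{Notation}

Logarithms are to base $2$ unless another base is shown. We write $\oplus$ for coordinatewise XOR and $\one[E]$ for the indicator of $E$. The \emph{weight} of a binary string is its number of ones. Throughout, $p$ is a fixed odd prime, and implied constants may depend on $p$. When $n=p^m$, we list $\FF_p^m$ in lexicographic order and identify strings in $\{0,1\}^n$ with functions $\FF_p^m\to\{0,1\}\subseteq\FF_p$.

\section{The Reingold--Vadhan Question}

We state the question for any constant number $t$ of summands. The original version is the case $t=2$.

\begin{question}\label{q:rv}
Are there constants $t$ and $C$ such that, for all large $n$ and every $n^{-C}$-biased distribution $\mu$ on $\{0,1\}^n$, the distribution $\mu^{\oplus t}$ fools every read-once branching program of width $n$ with error $1/10$?
\end{question}

\noindent Here $\mu^{\oplus t}$ is the law of the XOR of $t$ independent samples from $\mu$. The other terms are defined as follows.

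\begin{definition}
For a random string $X\in\{0,1\}^n$ and a set $S$ of coordinates, let
\[ \bias_S(X)=\bigl|\EE(-1)^{\sum_{i\in S}X_i}\bigr|. \]
The string $X$, or its law, is \emph{$\varepsilon$-biased} if $\bias_S(X)\le\varepsilon$ for every nonempty $S$.
\end{definition}

\noindent For independent $X$ and $Y$ we have $\bias_S(X\oplus Y)=\bias_S(X)\bias_S(Y)$.

\begin{definition}
A \emph{read-once branching program of width $w$} has $w$ states and a fixed initial state. It reads $x_1,\ldots,x_n$ in order, and at step $i$ it moves to a state determined by $i$, $x_i$ and the current state. It accepts or rejects according to its final state. A distribution \emph{fools} the program with error $\eta$ if the acceptance probability under that distribution is within $\eta$ of the acceptance probability under the uniform distribution.
\end{definition}

\noindent A program of width $p$ can test whether the weight of its input is divisible by $p$. A uniform string passes this test with probability $1/p+o(1)$.

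\section{Main Results}

The case $p=3$ of our first theorem answers Question~\ref{q:rv} in the negative.

\begin{theorem}\label{thm:many}
For every odd prime $p$ there is a constant $c>0$ with the following property. Let $n=p^m$ with $m\ge2$, let $0<\varepsilon\le1/4$, and let $t$ be a positive integer such that
\begin{equation}\label{eq:range}
t\cdot\log\log(1/\varepsilon)\le \frac{c\log n}{\log\log n}.
\end{equation}
Then there is an $\varepsilon$-biased distribution $\mu$ on $\{0,1\}^n$ such that the XOR of any $t$ strings from its support has weight divisible by $p$.
\end{theorem}

\noindent We prove this in Section~\ref{sec:pf-many}. For constant $t$, the bias can be as small as $\exp(-n^{\Omega(1/\log\log n)})$. For bias $2^{-(\log n)^A}$, with $A$ any constant, the number of summands can be $\Omega(\log n/(\log\log n)^2)$.

\begin{remark}\label{rem:blocks}
The proof shows that the weight is divisible by $p$ on each of $p^{\lfloor m/2\rfloor}$ consecutive blocks. A program of width $p+1$ can check all of the blocks, and it accepts a uniform string with probability $2^{-\Omega(\sqrt n)}$.

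Restricting to distributions with a short seed does not help. By Hoeffding's inequality and a union bound, the uniform distribution on a suitable list of $O(n/\varepsilon^2)$ samples from $\mu$ is $2\varepsilon$-biased. It has the same divisibility property.
\end{remark}

\begin{remark}
Theorem~\ref{thm:many} determines the fixed moduli $M$ for which a constant number of summands with inverse-polynomial bias always fools the weight modulo $M$. If $M$ has an odd prime factor, no constant suffices. If $M$ is a power of $2$, each residue class is the support of a polynomial of degree less than $M$ over $\FF_2$, so $M-1$ summands suffice by~\cite{Vio09}. For general fixed $M$, generators with logarithmic seed length are known by other methods~\cite{LRTV09}.
\end{remark}

For two summands, the setting of the original question, the bias can be exponentially small.

\begin{theorem}\label{thm:two}
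For every sufficiently large $n$ divisible by $6$, there are $2^{1-n/2000}$-biased distributions $\mu_1,\mu_2$ on $\{0,1\}^n$ such that $x\oplus y$ has weight divisible by $3$ for every $x$ in the support of $\mu_1$ and every $y$ in the support of $\mu_2$.
\end{theorem}

\noindent We prove this in Section~\ref{sec:pf-two}. For identically distributed summands, take $\mu=(\mu_1+\mu_2)/2$. It satisfies the same bound on the bias, and a sample from $\mu^{\oplus2}$ has weight divisible by $3$ with probability at least $1/2$. The bias is optimal up to the constant in the exponent, because an $\varepsilon$-biased distribution is within $2^{n/2}\varepsilon$ of uniform in total variation.

\begin{remark}
Apply Theorem~\ref{thm:two} to $B=\Theta(\log^2n)$ coordinates and make the others uniform. The bias is then $n^{-\Omega(\log n)}$. The test has a depth-$3$ circuit of size $2^{O(\sqrt B)}=\mathrm{poly}(n)$, which guesses the residues of about $\sqrt B$ blocks and verifies each guess with a CNF. Thus a sum of two samples with bias $n^{-\Omega(\log n)}$ need not fool $\mathsf{AC}^0$ either.
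\end{remark}

We do not know whether exponentially small bias is possible with three summands. We can show that the number of summands in Theorem~\ref{thm:many} is nearly the largest for which its conclusion can hold. For quasi-polynomially small bias, the gap is a factor of $O((\log\log n)^2)$.

\begin{proposition}\label{prop:limit}
Let $n\ge2$, let $\mu$ be a $\frac12$-biased distribution on $\{0,1\}^n$, and let $t\ge11\log n$. Then the weight is not constant modulo $p$ on the support of $\mu^{\oplus t}$.
\end{proposition}

Section~\ref{sec:coding} collects the facts about codes that we use. Section~\ref{sec:proofs} contains the two constructions, followed by the proof of Proposition~\ref{prop:limit}.

\section{Coding Theory Preliminaries}
\label{sec:coding}

All of the facts in this section are standard. For a subspace $V\subseteq\FF_p^n$, or \emph{linear code}, let $V^\perp$ be its orthogonal complement under $\langle x,y\rangle=\sum_ix_iy_i$. The \emph{dual distance} of $V$ is the least number of nonzero entries in a nonzero vector of $V^\perp$. It exceeds $K$ exactly when any $K$ coordinates of a uniform element of $V$ are independent and uniform.

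\begin{definition}
The \emph{degree} of a function $f:\FF_p^m\to\FF_p$ is the least total degree of a polynomial representing it. The \emph{Reed--Muller code} $\RM(m,d)$ is the space of functions of degree at most $d$.
\end{definition}

\noindent We will often use the identity $\one[f=0]=1-f^{p-1}$. It shows that if $\pi:\FF_p^m\to\FF_p^s$ is linear, then the indicator of each fiber of $\pi$ has degree at most $(p-1)s$.

\begin{proposition}[Dual distance]\label{prop:dual}
Let $P$ be uniform in $\RM(m,(p-1)s)$. The values of $P$ on any set of at most $p^s$ points are independent and uniform.
\end{proposition}

\begin{proof}
Let $|A|\le p^s$ and $a\in A$. For a uniformly random linear map $\pi:\FF_p^m\to\FF_p^s$, the probability that $\pi(z)=\pi(a)$ for some $z\in A\setminus\{a\}$ is at most $(|A|-1)p^{-s}<1$. Hence some fiber indicator equals $1$ at $a$ and $0$ on the rest of $A$. Restriction to $A$ is therefore a linear map onto $\FF_p^A$, and it sends the uniform distribution to the uniform distribution.
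\end{proof}

\begin{proposition}[Products and sums]\label{prop:sum}
Let $f,g:\FF_p^m\to\{0,1\}$.
\begin{itemize}
\item[(a)] We have $\deg(f\oplus g)\le\deg f+\deg g$.
\item[(b)] If $\deg f<(p-1)m$, then the weight of $f$ is divisible by $p$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) follows from $f\oplus g=f+g-2fg$. For (b), each monomial of $f$ has a variable with exponent $0\le e<p-1$, and $\sum_{u\in\FF_p}u^e=0$ for such $e$. So $\sum_zf(z)=0$ in $\FF_p$.
\end{proof}

The second counterexample uses a random ternary code.

\begin{proposition}[Random codes]\label{prop:random}
Let $n$ be even, let $A$ be a uniform $(n/2)\times n$ matrix over $\FF_3$, and let $V=\ker A$.
\begin{itemize}
\item[(a)] A fixed set of vectors of rank $r$ lies in $V$ with probability $3^{-rn/2}$.
\item[(b)] If $V$ has some property with probability $1-o(1)$, then for large $n$ there is a subspace $V_0$ such that both $V_0$ and $V_0^\perp$ have that property.
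\end{itemize}
\end{proposition}

\begin{proof}
Each row of $A$ is orthogonal to the given vectors with probability $3^{-r}$, which gives (a). The matrix has full rank with probability $1-o(1)$. Conditioned on this event, each of $V$ and $V^\perp$ is a uniform subspace of dimension $n/2$. A union bound gives (b).
\end{proof}

\section{Proofs}
\label{sec:proofs}

We begin with four lemmas. The first two deal with parities of few coordinates. No function of uniform elements of $\FF_p$ is an exactly fair bit, because $p$ is odd. However, the error can be doubly exponentially small in the degree.

\begin{lemma}\label{lem:coin}
Let $r\ge2$ and $\ell=p^{r-1}$. There is a function $g:\FF_p^{r+2\ell}\to\{0,1\}$ of degree at most $(p-1)(r+2)$ such that $\EE(-1)^g=-p^{-\ell-r}$ on a uniform input.
\end{lemma}

\begin{proof}
For $u,v\in\FF_p^\ell$ and $0\le j<\ell$, let
\[ J_j(u,v)=\one[u_1v_1+\cdots+u_jv_j=1]. \]
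This function has degree at most $2(p-1)$ and mean $(1-p^{-j})/p$. Form a list containing $(p-1)/2$ copies of each $J_j$. The means of its entries add up to
\[ \frac{p-1}{2}\sum_{j=0}^{\ell-1}\frac{1-p^{-j}}p=a-\frac12+\frac{p^{-\ell}}2,
\qquad\text{where } a=\frac{(p-1)\ell}{2p}. \]
The number $a$ is an integer, and $0\le a<\ell/2$. Append $(p^r+1)/2-a$ copies of the constant function $1$. The list now has at most $(p-1)\ell/2+(p\ell+1)/2\le p^r$ entries. Pad it with zero functions to length $p^r$, and index it as $(h_\sigma)_{\sigma\in\FF_p^r}$. The means now add up to $(p^r+p^{-\ell})/2$.

Define $g(\sigma,u,v)=h_\sigma(u,v)$. Its mean is $(1+p^{-\ell-r})/2$. The expression $g=\sum_\tau\one[\sigma=\tau]\,h_\tau(u,v)$ gives the degree bound.
\end{proof}

\noindent Once the error of each bit is a small multiple of $1/n$, a mild reweighting removes almost all of it. It matters that this step does not enlarge the support.

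\begin{lemma}\label{lem:tilt}
Let $K$ be an odd positive integer. Let $X'\in\{0,1\}^n$ be a random string in which every set of at most $K$ coordinates is independent. Suppose that $\EE(-1)^{X'_i}=\beta$ for all $i$, where $|\beta|\le1/(4n)$. Then there is a random string $X$ with the same support as $X'$ such that $\bias_S(X)\le2^{1-K}$ whenever $1\le|S|\le K/2$.
\end{lemma}

\begin{proof}
Write $\chi_T(x)=(-1)^{\sum_{i\in T}x_i}$, and define
\[ W(x)=\prod_{i=1}^n\bigl(1-\beta(-1)^{x_i}\bigr)=\sum_T(-\beta)^{|T|}\chi_T(x). \]
We have $W(x)\ge1-n|\beta|\ge3/4$ for all $x$. Let $\PP(X=x)=W(x)\PP(X'=x)/\EE W(X')$.

Let $X''$ have fully independent coordinates with $\EE(-1)^{X''_i}=\beta$. For nonempty $S$ we have $\EE[W(X'')\chi_S(X'')]=0$, because each $i\in S$ contributes the factor $\EE[(-1)^{X''_i}-\beta]=0$. If $|S|$ and $|T|$ are both at most $K/2$, then $\chi_S\chi_T$ has the same expectation under $X'$ and $X''$. Expanding $W$ and subtracting, we get
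\[ \bigl|\EE[W(X')\chi_S(X')]\bigr|\le2\sum_{j\ge(K+1)/2}\binom nj|\beta|^j
\le2\sum_{j\ge(K+1)/2}4^{-j}=\frac43\,2^{-K}. \]
Dividing by $\EE W(X')\ge3/4$ gives the claim.
\end{proof}

The other two lemmas deal with parities of many coordinates, about which dual distance alone gives no information. They use the constant
\[ \gamma=\prod_{j\ge1}(1+p^{3-j})^{-1}\in(0,1). \]
Fix a finite field $F$ of characteristic $2$ that contains an element $\omega$ of multiplicative order $p$.

\begin{lemma}\label{lem:quad}
Let $m\ge0$, let $f:\FF_p^m\to F$ be not identically zero, and let $Q$ be uniform in $\RM(m,2)$. Then
\[ \PP\Bigl(\sum_zf(z)\omega^{Q(z)}\ne0\Bigr)\ge\gamma. \]
\end{lemma}

\begin{proof}
We prove the lower bound $\prod_{j=1}^m(1+p^{3-j})^{-1}$ by induction on $m$. It holds for $m=0$. For $m\ge1$, the law of $Q$ is invariant under invertible linear changes of coordinates, so we may choose coordinates depending on $f$. Write $z=(w,u)\in\FF_p^{m-1}\times\FF_p$ and
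\[ Q(w,u)=Q'(w)+uL(w)+au^2. \]
Here $Q'\in\RM(m-1,2)$, $L\in\RM(m-1,1)$ and $a\in\FF_p$ are independent and uniform. Then
\[ \sum_zf(z)\omega^{Q(z)}=\sum_wf'(w)\omega^{Q'(w)},
\qquad\text{where } f'(w)=\sum_uf(w,u)\omega^{uL(w)+au^2}. \]
Since $f'$ is independent of $Q'$, it suffices to show that $f'$ is not identically zero with probability at least $(1+p^{3-m})^{-1}$.

Suppose first that the support of $f$ has at most $p^{m-1}$ points, and let $z_0$ be one of them. There are $(p^m-1)/(p-1)\ge p^{m-1}$ lines through $z_0$, so one of them contains no other point of the support. Choose coordinates in which this line is $\{w_0\}\times\FF_p$. Then $f'(w_0)$ is $f(z_0)$ times a power of $\omega$, and is never zero.

Otherwise, take any coordinates. The set $B$ of those $w$ for which $f(w,\cdot)$ is not identically zero has more than $p^{m-2}$ elements. Condition on $a$. The Vandermonde matrix $(\omega^{uy})_{u,y\in\FF_p}$ is invertible. So for each $w\in B$ there is a value $y_w$ such that $L(w)=y_w$ implies $f'(w)\ne0$. The events $L(w)=y_w$ are pairwise independent, and each has probability $1/p$. If $N$ is the number that occur, then $\EE N\ge p^{m-3}$ and $\EE N^2\le(\EE N)^2+\EE N$. By the Cauchy--Schwarz inequality,
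\[ \PP(N>0)\ge\frac{(\EE N)^2}{\EE N^2}\ge\frac1{1+p^{3-m}}. \qedhere \]
\end{proof}

\begin{lemma}\label{lem:zeros}
Let $s\ge1$, let $P$ be uniform in $\RM(m,(p-1)s+2)$, and let $Y(z)=\one[P(z)=0]$. For every nonempty $S\subseteq\FF_p^m$,
\[ \bias_S(Y)\le\exp\Bigl(-\frac\gamma p\min\{|S|,p^s\}\Bigr). \]
\end{lemma}

\begin{proof}
We first claim that for every nonempty $A\subseteq\FF_p^m$, every fixed function $P_0:A\to\FF_p$, and $Q$ uniform in $\RM(m,2)$,
\begin{equation}\label{eq:fiber}
\bigl|\EE(-1)^{|\{z\in A\,:\,P_0(z)+Q(z)=0\}|}\bigr|\le1-\frac{2\gamma}p.
\end{equation}
For $b\in\FF_p$, let $N_b$ count the points of $A$ at which $P_0+Q=b$. In $F$ we have
\[ \sum_bN_b\,\omega^b=\sum_{z\in A}\omega^{P_0(z)}\omega^{Q(z)}. \]
By Lemma~\ref{lem:quad}, this is nonzero with probability at least $\gamma$. In that event the numbers $N_b$ do not all have the same parity, since $F$ has characteristic $2$ and $\sum_b\omega^b=0$. Hence $|\frac1p\sum_b(-1)^{N_b}|\le1-2/p$ in that event. Adding a constant to $Q$ does not change its law, so $\EE(-1)^{N_0}=\EE[\frac1p\sum_b(-1)^{N_b}]$. This proves~\eqref{eq:fiber}.

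Now put $k=\min\{|S|,p^s\}$ and fix $k$ points of $S$. Under a uniformly random linear map to $\FF_p^s$, the expected number of colliding pairs among them is $\binom k2p^{-s}\le k/2$. We may therefore fix a linear map $\pi:\FF_p^m\to\FF_p^s$ with $|\pi(S)|\ge k/2$.

Let $P_0$ be uniform in $\RM(m,(p-1)s+2)$, and let $(Q_y)_{y\in\FF_p^s}$ be uniform in $\RM(m,2)$, all independent. The function
\[ z\longmapsto P_0(z)+\sum_y\one[\pi(z)=y]\,Q_y(z) \]
has the same law as $P$, because the second term lies in $\RM(m,(p-1)s+2)$. Condition on $P_0$. The numbers of zeros of this function in the sets $S\cap\pi^{-1}(y)$ are then independent, and \eqref{eq:fiber} applies to each nonempty one. Thus $\bias_S(Y)\le(1-2\gamma/p)^{k/2}\le e^{-\gamma k/p}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:many}}
\label{sec:pf-many}

By Proposition~\ref{prop:sum}, it is enough to find a small-bias distribution supported on Boolean functions of low degree over $\FF_p$. We obtain it as the XOR of two independent strings. For the first, we take several random Reed--Muller codewords and convert their symbols at each position into one nearly fair bit. The dual distance of the code then takes care of small parities. The second string is the indicator of the zero set of one more random codeword. It takes care of large parities and, unlike independent noise, it has low degree.

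\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $s$ be the least positive integer such that $K=p^s$ is at least $(2p/\gamma)\ln(1/\varepsilon)$. Let $r=1+\lceil\log_pm\rceil$ and $\ell=p^{r-1}$. Then $r\ge2$ and $\ell\ge m$, while
\[ s=O(\log\log(1/\varepsilon))\qquad\text{and}\qquad r=O(\log\log n). \]

Let $g$ be the function from Lemma~\ref{lem:coin}. Choose $P_1,\ldots,P_{r+2\ell}$ independently and uniformly from $\RM(m,(p-1)s)$, and define
\[ X'(z)=g\bigl(P_1(z),\ldots,P_{r+2\ell}(z)\bigr). \]
By Proposition~\ref{prop:dual}, every set of at most $K$ coordinates of $X'$ is independent. Each coordinate satisfies $\EE(-1)^{X'(z)}=-p^{-\ell-r}$, and $p^{-\ell-r}\le1/(9n)$. Let $X$ be the string given by Lemma~\ref{lem:tilt}. Let $Y$ be as in Lemma~\ref{lem:zeros}, independent of $X$. We take $\mu$ to be the law of $X\oplus Y$.

We first check the bias. If $1\le|S|\le K/2$, then $\bias_S(X)\le2^{1-K}\le e^{-\gamma K/(2p)}$, where the last inequality uses $K\ge3$ and $\gamma/(2p)\le1/6$. If $|S|>K/2$, then $\bias_S(Y)\le e^{-\gamma K/(2p)}$ by Lemma~\ref{lem:zeros}. In both cases,
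\[ \bias_S(X\oplus Y)=\bias_S(X)\bias_S(Y)\le e^{-\gamma K/(2p)}\le\varepsilon. \]

Next we bound the degree. Since $X$ has the same support as $X'$, it always has degree at most $(p-1)^2s(r+2)$. The function $Y=1-P^{p-1}$ has degree at most $(p-1)((p-1)s+2)\le2(p-1)^2s$. By Proposition~\ref{prop:sum}(a), the XOR $f$ of any $t$ strings from the support of $\mu$ satisfies
\[ \deg f\le t\,(p-1)^2s(r+4)=O\bigl(t\cdot\log\log(1/\varepsilon)\cdot\log\log n\bigr). \]
If the constant $c$ in~\eqref{eq:range} is small enough, this is less than $(p-1)m/2$.

Finally, fix the first $\lfloor m/2\rfloor$ variables of $f$ in any way. The result is a Boolean function of $\lceil m/2\rceil$ variables with degree less than $(p-1)\lceil m/2\rceil$. By Proposition~\ref{prop:sum}(b), its weight is divisible by $p$. This is the statement about blocks in Remark~\ref{rem:blocks}, and summing over the blocks proves the theorem.
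\end{proof}

\subsection{Proof of Theorem~\ref{thm:two}}
\label{sec:pf-two}

For two summands, orthogonality can take the place of low degree. Write bits as signs, and view the cube $H=\{1,-1\}^n$ as a subset of $\FF_3^n$. If $x,y\in H$ differ in $w$ coordinates, then $\langle x,y\rangle=n-2w$ in $\FF_3$. So we draw one sample from a code and the other from its dual. A random code of dimension $n/2$ should contain about $2^n3^{-n/2}$ points of $H$, which is exponentially many. The work is in showing that these points have small bias.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $V=\ker A$ be as in Proposition~\ref{prop:random}. For $x\in H$, let $\chi_S(x)=\prod_{i\in S}x_i$, regarded as a real number. Put
\[ Z_S=\sum_{x\in V\cap H}\chi_S(x),\qquad M=2^n3^{-n/2},\qquad \delta=2^{-n/2000}. \]
Then $\EE Z_\emptyset=M\ge2^{n/5}$, and $\EE Z_S=0$ for nonempty $S$. We claim that with probability $1-o(1)$,
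\begin{equation}\label{eq:good}
|Z_S-\EE Z_S|\le\delta M\qquad\text{for all }S.
\end{equation}
For large $n$, \eqref{eq:good} implies that $V\cap H$ is nonempty and that the uniform distribution on it is $2\delta$-biased. By Proposition~\ref{prop:random}(b), there is then a subspace $V_0$ for which the uniform distributions $\mu_1$ on $V_0\cap H$ and $\mu_2$ on $V_0^\perp\cap H$ are both $2\delta$-biased. If $x$ and $y$ lie in their respective supports and differ in $w$ coordinates, then $n-2w\equiv0\pmod3$. Since $3$ divides $n$, it divides $w$. It remains to prove the claim.

First consider sets with $|S|<n/100$, including the empty set. For $x,x'\in H$, the events $x\in V$ and $x'\in V$ are independent unless $x'=\pm x$. Hence $\mathrm{Var}(Z_S)\le2M$. By Chebyshev's inequality, \eqref{eq:good} fails for a given $S$ with probability at most $2/(\delta^2M)\le2^{1-0.199n}$. The binary entropy of $1/100$ is less than $0.09$, so there are at most $2^{0.09n}$ such sets. Their total failure probability is $o(1)$.

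For $|S|\ge n/100$ we use the moment of order $k=4000$. The \emph{relation space} of a tuple $(x^1,\ldots,x^k)\in H^k$ is the subspace $\{a\in\FF_3^k:\sum_la_lx^l=0\}$. For a subspace $R\subseteq\FF_3^k$, let $G(R)$ be the sum of $\prod_l\chi_S(x^l)$ over the tuples whose relation space equals $R$. Let $G^+(R)$ be the same sum over the tuples whose relation space contains $R$. By Proposition~\ref{prop:random}(a),
\[ \EE Z_S^k=\sum_R3^{-(k-\dim R)n/2}\,G(R). \]
By M\"obius inversion, $G(R)$ is a linear combination of the numbers $G^+(R')$ with $R'\supseteq R$, and the coefficients do not depend on $n$ or $S$. The factor $3^{-(k-\dim R)n/2}$ only increases when $R$ is replaced by $R'$. So there is a constant $C_k$ such that
\begin{equation}\label{eq:moment}
\EE Z_S^k\le C_k\max_R\,3^{-(k-\dim R)n/2}\,|G^+(R)|.
\end{equation}

Fix $R$ and let $j=\dim R$. The relation space of a tuple contains $R$ exactly when $(x^1_i,\ldots,x^k_i)\in R^\perp$ for every coordinate $i$. The sum $G^+(R)$ therefore factors over the coordinates:
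\[ G^+(R)=2^{kn}\,\alpha^{|S|}\rho^{\,n-|S|},
\qquad \rho=\PP(y\in R^\perp),\qquad \alpha=\EE\bigl[y_1\cdots y_k\,\one[y\in R^\perp]\bigr], \]
where $y$ is uniform in $\{1,-1\}^k$. On $R^\perp$, some $j$ coordinates are determined by the others, so $|\alpha|\le\rho\le2^{-j}$.

We need a second bound on $\alpha$. Let $\zeta$ be a primitive complex cube root of unity and let $\theta=\sqrt3/2$. We have $\one[y\in R^\perp]=|R|^{-1}\sum_{a\in R}\zeta^{\langle a,y\rangle}$. Also $|\EE[y_l\zeta^{a_ly_l}]|\le\theta$ for every $a_l\in\FF_3$. It follows that $|\alpha|\le\theta^k$. Combining the bounds,
\[ \frac{3^{-(k-j)n/2}\,|G^+(R)|}{M^k}=3^{jn/2}|\alpha|^{|S|}\rho^{\,n-|S|}
\le\theta^{jn}\min\{1,2^j\theta^k\}^{|S|}. \]
If $j\ge k/10$, the right side is at most $\theta^{kn/10}$. If $j<k/10$, it is at most $(2^{1/10}\theta)^{kn/100}$. Since $\theta<2^{-1/5}$, both quantities are at most $2^{-kn/1000}=\delta^{2k}$.

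Now \eqref{eq:moment} gives $\EE Z_S^k\le C_k\delta^{2k}M^k$. As $k$ is even, Markov's inequality yields
\[ \PP(|Z_S|>\delta M)\le C_k\delta^k=C_k2^{-2n}. \]
A union bound over at most $2^n$ sets establishes~\eqref{eq:good}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:limit}}

A product of logarithmically many differences of samples can isolate one coordinate. This is incompatible with a fixed weight modulo $p$.

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Write bits as signs, so that XOR is coordinatewise multiplication. Suppose that the weight is constant modulo $p$ on the support of $\mu^{\oplus t}$. Then $\sum_i\prod_{j=1}^tx^j_i$ has the same residue for all $x^1,\ldots,x^t$ in the support of $\mu$. Expanding the product below, we find that for all $x^j,y^j$ in the support,
\begin{equation}\label{eq:diff}
\sum_{i=1}^n\prod_{j=1}^t(x^j_i-y^j_i)\equiv0\pmod p.
\end{equation}

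Let $A$ be a set of at least two coordinates. For independent $x,y\sim\mu$,
\[ \EE\Bigl(\frac1{|A|}\sum_{i\in A}x_iy_i\Bigr)^2\le\frac1{|A|}+\frac14\le\frac34. \]
So some pair in the support disagrees on a nonempty subset of $A$ of size at most $\frac12(1+\sqrt3/2)|A|\le0.934|A|$. If $A$ is a single coordinate, some pair disagrees on it, because its bias is less than $1$.

Start with the set of all coordinates and choose the pairs $(x^j,y^j)$ in turn by this rule. After each choice, keep only the coordinates on which the pair disagrees. Since $0.934^{11}<1/2$ and $t\ge11\log n$, exactly one coordinate remains at the end. The left side of~\eqref{eq:diff} is then $\pm2^t$, which is not divisible by $p$.
\end{proof}

\end{document}
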